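# Random Field Induced Order at All Field Strengths, for Classical and Quantum Spins

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine when an i.i.d. field along the $Y$ axis makes the nearest neighbor $XY$ model on $\mathbb Z^d$, $d\ge2$, order along the $X$ axis. If the support of the field is symmetric and is not $\{0\}$, order occurs at low temperature exactly when the support meets $(-4d,4d)$. In particular, Gaussian fields of every strength $\epsilon$ induce order. For large $\epsilon$ the transition temperature is $\exp(-\epsilon^{2/d+o(1)})$. We also prove random field induced order, with the same threshold, for the quantum $XY$ model of large spin, down to zero temperature.

## 1. Introduction

A random field directed along one axis can make a planar ferromagnet order along the other. To our knowledge, this has been proved at positive temperature only for classical spins in weak fields. We remove both restrictions and find the exact range of fields in which the effect occurs.

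Let $d\ge2$, let $\sigma_x=(u_x,v_x)\in\mathbb S^1$, and let $(h_x)_{x\in\mathbb Z^d}$ be i.i.d. real variables with law $\nu$. Throughout, $\Lambda\subset\mathbb Z^d$ is a finite set with connected complement, and the spins outside $\Lambda$ are fixed to a boundary condition $\sigma^0=(u^0,v^0)$. The Hamiltonian is

$$
H=-\sum_{\langle xy\rangle\cap\Lambda\neq\varnothing}(u_xu_y+v_xv_y)-\sum_{x\in\Lambda}h_xv_x ,\tag{1.1}
$$

and $\langle\cdot\rangle$ is the Gibbs state at inverse temperature $\beta$.

The quantum model of spin $S$ is obtained by replacing $u_x,v_x$, for $x\in\Lambda$, by the normalized spin operators $S^1_x/S$ and $S^2_x/S$. We denote these again by $u_x,v_x$. The value $\beta=\infty$ refers to the limit of the finite volume Gibbs states.

In both models $H$ is symmetric under $u\mapsto-u$, apart from the boundary condition. We ask for which $\nu$ this symmetry is broken. Earlier work falls into three groups.

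- **Weak fields.** Crawford proved order for Kac interactions [C1], and then for (1.1) with $d=3$ [C2]. Crawford and Ruszel [CR] treated $d=2$. The last two papers take $h_x=\epsilon\alpha_x$ with $\alpha_x$ standard Gaussian, $\epsilon$ small and $\sigma^0\equiv e_1$. They rest on a spin wave expansion, which requires a weak field.

- **Zero temperature.** Wehr, Niederberger, Sanchez-Palencia and Lewenstein [W+] showed that the classical ground states are magnetized. Feldman [F1, F2] studied ground states in strong fields. He found that rare regions sustain a transverse magnetization for Gaussian fields of any width, and up to a critical amplitude for two-valued fields.

- **Quantum spins.** The proposed realizations of the effect, in cold atoms [W+] and graphene [ALL], are quantum. There is numerical work on chains [N+] and a mean field theory [B+]. The large spin method of Biskup, Chayes and Starr [BCS] uses reflection positivity, which the field destroys.

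### 1.1. Main Results

Put $h_*=\operatorname{dist}(0,\operatorname{supp}\nu)$.

**Theorem 1.1 (Order).** *Suppose that $\operatorname{supp}\nu=-\operatorname{supp}\nu\ne\{0\}$ and $h_*<4d$. Fix $\kappa,\eta\in(0,1)$.*

*(1) There are $m>0$, $\beta_0<\infty$ and a set $\mathbb D\subset\mathbb Z^d$, determined by the field, with $\mathbb P(x\in\mathbb D)\le\eta$ for all $x$, such that the following holds in the classical model. For all $\beta\ge\beta_0$, all $\Lambda$, and all boundary conditions with $u^0\ge\kappa$,*

$$
\langle u_x\rangle\ge m\quad\text{for }x\in\Lambda\setminus\mathbb D,\qquad \langle u_x\rangle\ge0\quad\text{for }x\in\Lambda .
$$

*(2) Suppose also that $\mathbb E e^{a|h_0|}<\infty$ for some $a>0$. Then there is $S_0$ such that the same statement holds in the quantum model, uniformly in $S\ge S_0$ and $\beta\in[\beta_0,\infty]$.*

The set $\mathbb D$ is covariant under a sublattice of translations, so almost surely its density is at most $\eta$. Taking limits and using the symmetry, we obtain two infinite volume states with opposite, nonzero horizontal magnetization.

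**Theorem 1.2 (Absence of order).** *Consider the classical model with $h_*\ge4d$ and $\beta<\infty$, or the quantum model with $h_*>4d$, any $S$ and any $\beta\le\infty$. There are $\theta<1$ and $C<\infty$ such that, almost surely,*

$$
0\le\langle u_x\rangle\le\theta^{\operatorname{dist}(x,\Lambda^c)}\qquad\text{whenever }u^0\ge0 .
$$

*For an arbitrary boundary condition,*

$$
\Big||\Lambda|^{-1}\sum_{x\in\Lambda}\langle u_x\rangle\Big|\le C\big(|\partial\Lambda|/|\Lambda|\big)^{1/2},
$$

*where $|\partial\Lambda|$ is the number of bonds leaving $\Lambda$.*

Thus fields $h_x=\pm\epsilon$ order the classical model at low temperature if and only if $0<\epsilon<4d$. Gaussian fields always order it, whatever their mean and their nonzero variance. For strong Gaussian fields we can locate the transition.

**Theorem 1.3 (Transition temperature).** *Let $h_x=\epsilon\alpha_x$ with $\alpha_x$ standard Gaussian. Consider the classical model on $\Lambda_N=[-N,N]^d$ with $\sigma^0\equiv e_1$. There are $c,C,\epsilon_0>0$, depending only on $d$, such that for $\epsilon\ge\epsilon_0$:*

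1. *if $\log\beta\ge C\epsilon^{2/d}\log\epsilon$, then $\liminf_N\mathbb E\langle u_0\rangle>0$;*
2. *if $\log\beta\le c\,\epsilon^{2/d}(\log\epsilon)^{-1/d}$, then $\lim_N\mathbb E\langle u_0\rangle=0$.*

**Extensions and limitations.** Theorem 1.1 allows non-constant boundary conditions with a uniformly positive horizontal component, as anticipated in [C2]. Part (1) also holds for spins in $\mathbb S^{n-1}$ and fields of full support in the hyperplane $e_1^\perp$; see §9.3.

For weak fields, [C2, CR] give more than we do in two respects: a magnetization close to $e_1$, and a polynomial bound on $\beta_0$. Our $S_0$ depends on $\nu$, and we do not prove order for spin $\frac12$.

### 1.2. Some Intuition and an Outline of the Paper

Replacing every $u_x$ by $|u_x|$ never raises the energy. We call this *folding*. In a folded energy minimizer each spin points along its local field, so $u_y>0$ forces $u_x>0$ at every neighbor $x$ of $y$.

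Certain finite patterns of the field, which we call *seeds*, rule out $u\equiv0$ in a minimizer, whatever happens around them. A large block is very likely to contain a seed. In such a block, every near minimizer has $|u|\ge\delta$ with a constant sign. The number $\delta$ may be tiny, but it does not depend on the temperature. At low enough temperature the blocks therefore behave like Ising spins, and a Peierls argument applies. No expansion in the field is needed.

The role of rare regions at zero temperature is Feldman's observation. Folding is the reflection behind Wolff's embedded Ising model [Wo]. We follow [C2] in separating clean contours from dirty ones.

For quantum spins we implement the classical surgery on a contour as a quantum channel. The energy–entropy inequality, applied with an exponential weight as in an Agmon estimate, then bounds the probability of the contour uniformly in the temperature. A different quantum Peierls argument, for Ising magnets, appears in [YL].

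Section 2 collects standard tools, and §3 defines clean regions and contours. In §4 we state the Peierls estimate and deduce Theorem 1.1. The surgery is carried out in §5, and the estimate is proved in §6. Theorems 1.2 and 1.3 are proved in §7 and §8. The facts about the field used in §3 are proved in §9.

## 2. Preliminaries

We write $e_1,e_2,\dots$ for the basis of spin space, $\hat e_i$ for that of the lattice, and $t_\pm=\max(\pm t,0)$. In §§3–6, constants $C$ may depend on $d,\nu,\kappa$ and the coarse-graining parameters. They never depend on $\Lambda$, $\sigma^0$, $\beta$, $S$ or the contour.

### 2.1. Positivity

Suppose that $u^0\ge0$. We allow an extra term $-\lambda\sum_{x\in\Lambda} u_x$ in $H$, with $\lambda\ge0$.

In the classical model, given $v$, the signs of the $u_x$ form an Ising ferromagnet in a nonnegative field. We use its Edwards–Sokal coupling [ES]. Given $\sigma$, open each bond independently with probability $1-e^{-2\beta(u_xu_y)_+}$, and treat $\lambda$ as the coupling to a ghost site. Given $v$ and the open bonds, clusters attached to $\Lambda^c$ or to the ghost have sign $+$. The other clusters have independent fair signs.

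**Lemma 2.1.** *In both models, $\langle u_xf\rangle\ge0$ for every nonnegative function $f$ of $(v_y)_{y\ne x}$.*

*Proof.* The classical case follows from the coupling. In the quantum case, use an eigenbasis of the $v_y$ in which each $u_y$ has nonnegative entries. The off-diagonal entries of $-H$ are then nonnegative. Hence $e^{-\beta H}$, $u_x$ and $f$ all have nonnegative entries. ∎

### 2.2. Coherent states

For $\sigma\in\mathbb S^2$, let $|\sigma\rangle$ be the spin coherent state, and let $d\sigma$ be normalized surface measure. For a function $f$ of $n$ spins, set

$$
\operatorname{Op}(f)=(2S+1)^n\int f(\sigma)\,|\sigma\rangle\langle\sigma|\,d\sigma ,
$$

using product states. We need the following facts [L].

- The map $\operatorname{Op}$ is positive and $\operatorname{Op}(1)=1$.
- The normalized spin $\mathbf s=(S^1,S^2,S^3)/S$ satisfies $\langle\sigma|\mathbf s|\sigma\rangle=\sigma$ and $\mathbf s=(1+S^{-1})\operatorname{Op}(\sigma)$.
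- For one spin, $|\langle\sigma|\sigma'\rangle|=\cos^{2S}(\vartheta/2)$, where $\vartheta$ is the angle between $\sigma$ and $\sigma'$.

The quantum Gibbs state defines a probability measure $\mu$ on $(\mathbb S^2)^\Lambda$ by $\int f\,d\mu=\langle\operatorname{Op}(f)\rangle$. In the classical model, $\mu$ denotes the Gibbs measure.

**Lemma 2.2.** *Let $f$ be a real function of $n$ spins, with supremum and Lipschitz constant at most $B$, and let $|t|\le t_0$. Then*

$$
\|[\operatorname{Op}(f),\mathbf s_x]\|+\|\operatorname{Op}(e^{tf})-e^{t\operatorname{Op}(f)}\|\le C(n,B,t_0)\,S^{-1/2}.
$$

*Proof.* Write $\operatorname{Op}(f)=I^*fI$, where $(I\psi)(\sigma)=(2S+1)^{n/2}\langle\sigma|\psi\rangle$ is an isometry. With $P=II^*$,

$$
\operatorname{Op}(g)\operatorname{Op}(f)-\operatorname{Op}(gf)=I^*g\,[P,f]\,I .
$$

The function $(2S+1)\cos^{2S}(\vartheta/2)$ has integral at most $2$, and its integral against $\vartheta$ is $O(S^{-1/2})$. Schur's test gives $\|[P,f]\|\le C_n\operatorname{Lip}(f)S^{-1/2}$. This yields the commutator bound, and by induction

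$$
\|\operatorname{Op}(f)^j-\operatorname{Op}(f^j)\|\le C_n\,jB^jS^{-1/2}.
$$

Now sum the exponential series. ∎

### 2.3. The energy–entropy inequality

The following is due to Roepstorff [R] and Araki and Sewell [AS].

**Lemma 2.3.** *Let $(A_\omega)$ be a measurable family of operators. Suppose that $a=\int\langle A_\omega^*A_\omega\rangle d\omega$ and $b=\int\langle A_\omega A_\omega^*\rangle d\omega$ are positive and finite. Then*

$$
\int\langle A_\omega^*[H,A_\omega]\rangle\,d\omega\ge-\beta^{-1}a\log(b/a).
$$

*Proof.* Diagonalize $H$, with energies $E_j$ and Gibbs weights $p_j$. Give the pair $(i,j)$ the mass $p_j\int|\langle i|A_\omega|j\rangle|^2d\omega$. The total mass is $a$. The integral of $E_i-E_j$ is the left side, and the integral of $e^{-\beta(E_i-E_j)}$ is $b$. Apply Jensen's inequality. ∎

## 3. Coarse-Graining, Contours, and Disorder Types

In §§3–6 we assume the hypotheses of Theorem 1.1. A *configuration* takes values in $\mathbb S^1$ when we study the classical model, and in $\mathbb S^2$ when we study the quantum model. Its energy is (1.1), which does not involve the third component. Configurations are extended by $\sigma^0$ outside $\Lambda$. The fold $\hat\sigma$ of $\sigma$ is obtained by replacing each $u_x$ by $|u_x|$.

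Fix an integer $\ell\ge3$. A *block* is a cube $Q=\ell z+\{0,\dots,\ell\}^d$ with $z\in\mathbb Z^d$, and $Q^+=\ell z+\{-1,\dots,\ell+1\}^d$. Two blocks are *adjacent* if their indices are nearest neighbors, and *touch* if they share a site. Distinct blocks whose indices agree modulo $2$ have disjoint sets $Q^+$.

Let $\Gamma$ be a finite set of blocks, connected under touching. Put

$$
U=\bigcup_{Q\in\Gamma}Q^+,\qquad \partial U=\{y\notin U:\ y\text{ has a neighbor in }U\}.
$$

The remaining blocks split into components under adjacency. Let $c(\Gamma)$ be the union of $\Gamma$ and the finite components.

### 3.1. Disorder

**Lemma 3.1 (Seeds).** *There are a cube $D$, values $\bar h_x\in\operatorname{supp}\nu$ for $x\in D$, and $\zeta>0$ with the following property. If $|h-\bar h|\le\zeta$ on $D$, then the energy of any configuration with $u\equiv0$ on $D$ can be strictly lowered by changing the spins in $D$.*

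A *seed* is a translate of $D$ on which $h$ is within $\zeta$ of the translate of $\bar h$. Fix constants $M\ge2d$ and $M'$.

A block is *clean* if it contains a seed and $|h|\le M$ on it. A set $\Gamma$ as above is *clean* if at least half of its blocks are clean. In the quantum case we also require

$$
\sum_{x\in U\cup\partial U}|h_x|\le M'|\Gamma| .\tag{3.1}
$$

Blocks and sets that are not clean are *dirty*.

**Proposition 3.2.** *Given $A'>0$, one can choose $\ell,M,M'$ so that $\mathbb P(\Gamma\text{ is dirty})\le e^{-A'|\Gamma|}$ for every $\Gamma$.*

Both statements are proved in §9.

### 3.2. Contours

Let $E_Q$ be the sum of the terms of $H$ that involve a site of $Q\cap\Lambda$. Define

$$
k_Q(\sigma)=E_Q(\sigma)-\min\{E_Q(\tau):\ \tau=\hat\sigma\text{ outside }Q\cap\Lambda\}.
$$

This is the energy gained by folding and then relaxing the spins in $Q$. It is nonnegative and depends only on the spins in $Q^+$. For clean $Q$, its supremum and Lipschitz constant are at most $C$.

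Given $\delta>0$, call $Q$ *good with sign $\pm$* if $\pm u\ge\delta$ throughout $Q$. Otherwise call it *bad*. The next lemma is proved in §5.

**Lemma 3.3.** *There are $\delta\in(0,\kappa]$ and $\gamma\in(0,1]$ such that $k_Q(\sigma)\ge\gamma$ whenever $Q$ is clean and is bad for $\sigma$.*

Fix these constants. Touching good blocks have the same sign, and a good block that meets $\Lambda^c$ has sign $+$. Only finitely many blocks are bad.

We use Kesten's lemma on boundaries, in the form proved by Timár [T]. If $\Gamma$ is finite and connected under touching, and $O$ is a component of its complement, then the blocks of $O$ that touch $\Gamma$ are connected under adjacency.

A *contour* is a pair $(\Gamma,s)$, where $s$ assigns a sign to each component $O$ of the complement of $\Gamma$. We require $s(O)=+$ whenever some block of $O$ meets $\Lambda^c$. A configuration *realizes* $(\Gamma,s)$ if all blocks of $\Gamma$ are bad and, for every $O$, the blocks of $O$ that touch $\Gamma$ are good with sign $s(O)$.

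**Lemma 3.4.** *If $Q$ is not good with sign $+$, then $\sigma$ realizes a contour with $Q\in c(\Gamma)$.*

*Proof.* Consider the maximal sets $\Gamma$ of bad blocks that are connected under touching. By Kesten's lemma, each component $O$ of the complement of such a set has a single sign $s(O)$ along $\Gamma$.

Suppose that a block lies in no $c(\Gamma)$. Take a path of adjacent blocks from it to infinity, and reroute the path along the outer boundary of each $\Gamma$ that it meets. The new path is good, so the block has sign $+$.

Hence $Q\in c(\Gamma)$ for some $\Gamma$. Choose $c(\Gamma)$ maximal. The blocks on the outer boundary of $\Gamma$ then lie in no $c(\Gamma')$, so the infinite component has sign $+$.

Finally, suppose that a finite component $O$ has a block meeting $\Lambda^c$. Since $\Lambda^c$ is connected, this block is joined to infinity by a path of adjacent blocks that all meet $\Lambda^c$. The last of them before the path first leaves $O$ touches $\Gamma$. It is therefore good with sign $+$, and $s(O)=+$. ∎

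## 4. Statement of the Peierls Estimate and Proof of Theorem 1.1

**Lemma 4.1 (The Peierls estimate).** *For every $A>0$ there are $\beta_0$ and $S_0$ such that, for $\beta\ge\beta_0$, for $S\ge S_0$ in the quantum case, and for every contour with $\Gamma$ clean,*

$$
\mu\big(\sigma\text{ realizes }(\Gamma,s)\big)\le e^{-A|\Gamma|}.
$$

*In the classical case one can take*

$$
\beta_0=C_d\,\gamma^{-1}\big(A+\ell^d\log(M\ell/\gamma)\big).\tag{4.1}
$$

*Proof of Theorem 1.1.* The number of pairs $(\Gamma,s)$ with $|\Gamma|=n$ and with a given block in $c(\Gamma)$ is at most $C_d^n$.

Let $\mathbb D$ be the union of all blocks that lie in $c(\Gamma)$ for some dirty $\Gamma$. By Proposition 3.2 we can choose $\ell,M,M'$ so that $\mathbb P(x\in\mathbb D)\le\eta$. This choice determines $\delta$ and $\gamma$.

Let $x\in\Lambda\setminus\mathbb D$ and let $Q$ be a block containing $x$. Every $\Gamma$ with $Q\in c(\Gamma)$ is clean. Apply Lemmas 3.4 and 4.1 with $A=C_d'+\log(1/\delta)$. For $C_d'$ large,

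$$
\mu(Q\text{ is not good with sign }+)\le\sum_{n\ge1}C_d^ne^{-An}\le\delta/4 .
$$

Therefore $\int u_x\,d\mu\ge\delta/2$. This integral equals $\langle u_x\rangle$ in the classical case and $\langle u_x\rangle/(1+S^{-1})$ in the quantum case. So we may take $m=\delta/2$.

The bound $\langle u_x\rangle\ge0$ is Lemma 2.1. The case $\beta=\infty$ follows by taking the limit. ∎

## 5. Surgery on a Contour

*Proof of Lemma 3.3.* Let $Q$ be clean, and suppose first that $k_Q(\sigma)=0$. Then $\hat\sigma$ minimizes $E_Q$ given its values outside $Q\cap\Lambda$. Also $u_xu_y\ge0$ on every bond of $Q$, because folding gains nothing.

Some site of $Q$ has $|u|>0$. If $Q\subset\Lambda$, this follows from Lemma 3.1. Otherwise it follows from $u^0\ge\kappa$.

Let $x\in Q\cap\Lambda$ have a neighbor with $|u_y|>0$. The spin $\hat\sigma_x$ maximizes its scalar product with the local field

$$
\Big(\sum_{y\sim x}|u_y|\Big)e_1+\Big(h_x+\sum_{y\sim x}v_y\Big)e_2 .
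$$

The first component of this field is positive, so $|u_x|>0$. Thus $u$ vanishes nowhere on $Q$, and it has a constant sign there.

There are finitely many possible shapes of $Q^+\cap\Lambda$. For each shape, the clean fields on $Q$ and the configurations on $Q^+$ with $u\ge\kappa$ off $\Lambda$ form a compact set, on which $k_Q$ is continuous. Hence there is $\delta\in(0,\kappa]$ such that $|u|\ge2\delta$ on $Q$ whenever $k_Q=0$. The closure of the set where $Q$ is bad is then disjoint from $\{k_Q=0\}$. So $k_Q$ has a positive minimum on it. ∎

Now fix a contour $(\Gamma,s)$ with $\Gamma$ clean. Choose a set $\Gamma'\subset\Gamma$ of clean blocks whose indices agree modulo $2$, with

$$
|\Gamma'|\ge2^{-d-1}|\Gamma| .
$$

If $y\notin U$, all blocks containing $y$ lie in one component $O$, and we put $s_y=s(O)$. Neighboring sites outside $U$ share a block, so they have the same label. Sites outside $U\cup\Lambda$ have label $+$.

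Define $T\sigma$ in three steps.

1. At sites $y\notin U$ with $s_y=-$, reverse all components except $v_y$.
2. Fold the spins in $U$.
3. For each $Q\in\Gamma'$, replace the spins in $Q\cap\Lambda$ by a measurably chosen minimizer of $E_Q$.

The map $T$ preserves the boundary condition, and the restriction of $T\sigma$ to $U$ depends only on the spins in $U$. Put

$$
k(\sigma)=\sum_{Q\in\Gamma'}k_Q(\sigma)-4d\sum_{y\in\partial U\cap\Lambda}(s_yu_y)_- .\tag{5.1}
$$

The summands in (5.1) depend on disjoint sets of spins.

**Lemma 5.1.** *For every configuration, $H(\sigma)-H(T\sigma)\ge k(\sigma)$. If $\sigma$ realizes $(\Gamma,s)$, then $k(\sigma)\ge\gamma|\Gamma'|$.*

*Proof.* For $Q\in\Gamma'$, the terms of $E_Q$ decrease by exactly $k_Q(\sigma)$. The other bonds inside $U$ do not increase in energy. The other field terms, and the bonds outside $U$, are unchanged.

On a bond with $x\in U$ and $y\in\partial U$, the energy increases by

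$$
u_xu_y-|u_x|s_yu_y\le2(s_yu_y)_- .
$$

The right side vanishes if $y\notin\Lambda$, and each $y$ lies on at most $2d$ such bonds. This proves the first claim.

Every $y\in\partial U$ lies in a block outside $\Gamma$ that touches $\Gamma$. If $\sigma$ realizes the contour, it follows that $s_yu_y>0$. The second claim now follows from Lemma 3.3. ∎

## 6. Proof of the Peierls Estimate

Let $\mathcal X$ be the event that $\sigma$ realizes $(\Gamma,s)$.

### 6.1. Classical spins

Let $V=\bigcup_{Q\in\Gamma'}Q\cap\Lambda$. Let $\underline H$ be the minimum of $H$ over the spins in $V$, regarded as a function of the remaining spins. Write $Z$ for the partition function, with the normalized a priori measure.

By Lemma 5.1, on $\mathcal X$ we have $H(\sigma)\ge\gamma|\Gamma'|+\underline H(T\sigma)$. Outside $V$, the map $T$ acts site by site. It is piecewise measure preserving and at most $2^{|U|}$-to-one. Therefore

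$$
Z\,\mu(\mathcal X)\le2^{|U|}e^{-\beta\gamma|\Gamma'|}\int e^{-\beta\underline H}.
$$

Put $\rho=\gamma/(4M(\ell+1)^d)$. Turning each spin of a clean block by an angle at most $\rho$ changes the energy by at most $\gamma/2$. Integrating over such a neighborhood of a minimizer gives

$$
Z\ge\Big[(\rho/\pi)^{(\ell+1)^d}e^{-\beta\gamma/2}\Big]^{|\Gamma'|}\int e^{-\beta\underline H}.
$$

Since $|U|\le(\ell+3)^d|\Gamma|$ and $|\Gamma'|\ge2^{-d-1}|\Gamma|$, the estimate follows, with (4.1). ∎

### 6.2. Quantum spins

Let $K=\operatorname{Op}(k)$. It is a sum of at most $C|\Gamma|$ operators with disjoint supports, each of norm at most $C$. Put

$$
t_0=2^{d+1}(A+2)/\gamma .
$$

We will show that $\int e^{t_0k}d\mu\le e^{2|\Gamma|}$. Since $t_0k\ge(A+2)|\Gamma|$ on $\mathcal X$, this proves the lemma.

**Step 1: the surgery as a channel.** Fix $\rho\in(0,1)$, and let $\sigma,\tau$ range over configurations on $U\cap\Lambda$. Let $p(\tau|\sigma)$ be the density of independent spins $\tau_x$, each uniform on the cap of radius $\rho$ about $(T\sigma)_x$. Then $p\le(C/\rho^2)^{|U|}$.

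Let $W$ be the product of the rotations $e^{i\pi S^2_y}$ over the sites $y\notin U$ with $s_y=-$. Set

$$
V_{\sigma,\tau}=(2S+1)^{|U\cap\Lambda|/2}\,p(\tau|\sigma)^{1/2}\,|\tau\rangle\langle\sigma|\otimes W .
$$

Integrating over $\sigma$ and $\tau$, we have

$$
\int V^*V=1,\qquad \int VV^*\le(C/\rho^2)^{|U|}.\tag{6.1}
$$

Write $H'=\int V^*HV$. Terms of $H$ that do not meet $U$ are the same in $H$ and $H'$.

Every other term is a coefficient $g$ times a product of one or two spin components at distinct sites. Let $f(\sigma)$ be the corresponding classical term. By the facts listed in §2.2, the quantum term is within $C|g|/S$ of $\operatorname{Op}(f)$ in norm. Its image in $H'$ is within $C|g|(\rho+S^{-1})$ of $\operatorname{Op}(f\circ T)$.

By (3.1), these coefficients have total absolute value at most $C|\Gamma|$. Lemma 5.1 and the positivity of $\operatorname{Op}$ therefore give

$$
H-H'\ge K-C(\rho+S^{-1})|\Gamma| .\tag{6.2}
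$$

**Step 2: an exponential weight.** For $0\le t\le t_0$, put

$$
G=e^{tK/2},\qquad H_t=\tfrac12(GHG^{-1}+G^{-1}HG).
$$

A term of $H$ fails to commute with at most two summands of $K$, and the summands commute with each other. By Lemma 2.2, conjugation by $G^{\pm1}$ changes a term with coefficient $g$ by at most $C(t_0)|g|S^{-1/2}$. Only terms meeting $U\cup\partial U$ change. Using (3.1) again,

$$
\|H_t-H\|\le C(t_0)S^{-1/2}|\Gamma| .\tag{6.3}
$$

**Step 3: a differential inequality.** Apply Lemma 2.3 to the operators $V_{\sigma,\tau}G$. By (6.1),

$$
a=a(t)=\langle e^{tK}\rangle\ge e^{-t\|K\|},\qquad b\le e^{t\|K\|}(C/\rho^2)^{|U|}.
$$

The Gibbs state commutes with $H$, so $\langle G^2H\rangle=\langle HG^2\rangle=\langle GH_tG\rangle$. Lemma 2.3 thus reads

$$
\langle G(H_t-H')G\rangle\le\beta^{-1}a\log(b/a).
$$

Since $a'(t)=\langle GKG\rangle$, inequalities (6.2) and (6.3) give

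$$
\frac{a'(t)}{a(t)}\le\Big[C\rho+C(t_0)S^{-1/2}+C\beta^{-1}\big(t_0+\log(2/\rho)\big)\Big]|\Gamma| .
$$

Choose $\rho$ small, and then $S_0$ and $\beta_0$ large, so that the bracket is at most $1/t_0$. As $a(0)=1$, we get $a(t_0)\le e^{|\Gamma|}$.

**Step 4: return to $\mu$.** Let $f$ be a summand of (5.1). We have $e^{t_0\operatorname{Op}(f)}\ge e^{-Ct_0}$, so Lemma 2.2 gives

$$
0\le\operatorname{Op}(e^{t_0f})\le\big(1+C(t_0)S^{-1/2}\big)e^{t_0\operatorname{Op}(f)} .
$$

The supports are disjoint, so we may take the tensor product of these inequalities. For $S_0$ large, the result is $\operatorname{Op}(e^{t_0k})\le e^{|\Gamma|}e^{t_0K}$. Hence $\int e^{t_0k}d\mu\le e^{2|\Gamma|}$. ∎

## 7. Absence of Order: Proof of Theorem 1.2

Almost surely $|h_x|\ge h_*$ for all $x$. Assume that $u^0\ge0$, and add the field $\lambda\ge0$ of §2.1. Write $m_x=\langle u_x\rangle\ge0$. We claim that for some $\theta<1$,

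$$
m_x\le\frac{\theta}{2d}\Big(\lambda+\sum_{y\sim x}m_y\Big),\qquad x\in\Lambda .\tag{7.1}
$$

**Quantum spins.** The identity $\langle[S^3_x,H]\rangle=0$ reads

$$
\Big\langle u_x\Big(h_x+\sum_{y\sim x}v_y\Big)\Big\rangle=\Big\langle v_x\Big(\lambda+\sum_{y\sim x}u_y\Big)\Big\rangle .
$$

Multiply by $\varsigma=\operatorname{sgn}h_x$, and apply Lemma 2.1 with $f=1+\varsigma v_y$ and with $f=1-\varsigma v_x$. The left side is at least $(|h_x|-2d)m_x$. The right side is at most $\lambda+\sum_{y\sim x}m_y$. This gives (7.1) with $\theta=2d/(h_*-2d)$.

**Classical spins.** Put $X=\lambda+\sum_{y\sim x}u_y$ and $Y=h_x+\sum_{y\sim x}v_y$. Given the other spins, the mean of $u_x$ is

$$
F_Y(X)=X\,g\big(\sqrt{X^2+Y^2}\big),\qquad g(r)=\frac{I_1(\beta r)}{rI_0(\beta r)}=\sum_{j\ge1}\frac{2\beta}{\beta^2r^2+z_j^2}.
$$

Here $I_0,I_1$ are modified Bessel functions and the $z_j$ are the positive zeros of $J_0$. So $g$ is decreasing. Since $|Y|\ge2d$, the odd function $F_Y$ satisfies $F_Y'\le g(2d)$.

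Condition on $v$ and the open bonds. Then $X=X_0+X_1$, where $X_0\ge0$ is fixed and $X_1$ is symmetric. The conditional mean of $F_Y(X)$ is that of

$$
\tfrac12\big[F_Y(X_1+X_0)-F_Y(X_1-X_0)\big]\le g(2d)X_0 .
$$

As $X_0$ is the conditional mean of $X$, we obtain (7.1) with $\theta=I_1(2d\beta)/I_0(2d\beta)<1$.

**Conclusion.** For $\lambda=0$, iterating (7.1) gives the first assertion.

For $\sigma^0\equiv e_2$, the maximum principle applied to (7.1) gives $m_x\le\chi\lambda$, where $\chi=\theta/(2d(1-\theta))$. By integration and symmetry, the partition function with this boundary condition satisfies

$$
\log\frac{Z(\pm\lambda)}{Z(0)}\le\tfrac12\beta\chi\lambda^2|\Lambda| .
$$

Changing the boundary condition changes $H$ by at most $2|\partial\Lambda|$ in norm. For any boundary condition, $\log Z$ is convex in $\lambda$. So the state without the extra field satisfies

$$
\lambda\Big|\sum_{x\in\Lambda}\langle u_x\rangle\Big|\le4|\partial\Lambda|+\tfrac12\chi\lambda^2|\Lambda|\qquad\text{for every }\lambda>0 .
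$$

Optimizing over $\lambda$ gives the second assertion. ∎

## 8. Strong Gaussian Fields: Proof of Theorem 1.3

In this section constants depend only on $d$, and $\epsilon$ is large.

### 8.1. Order

Take $\ell=\lceil C_1\epsilon^{2/d}\rceil$ and $M=\epsilon^2$. As a seed we now use a site $x$ and its neighbors, subject to

$$
|h_x|\le\frac1{4\epsilon},\qquad \pm h_{x\pm\hat e_i}\in[\epsilon,2\epsilon]\quad(1\le i\le d).
$$

This has probability at least $c\epsilon^{-2}$. A block is therefore dirty with probability at most $e^{-cC_1^d}+o(1)$. By (9.1) below, the bound of Proposition 3.2 holds for large $C_1$. We claim that Lemma 3.3 holds with

$$
\delta=(4\epsilon^2)^{-d\ell-1},\qquad\gamma=\delta^5 .
$$

Granting this, the proof in §4 and formula (4.1) give order as soon as $\log\beta\ge C\ell\log\epsilon$. That is part 1 of the theorem.

Let $Q$ be clean with $k_Q(\sigma)<\gamma$. We first find a site of $Q$ with $|u|\ge\frac12$. If $Q\not\subset\Lambda$, a boundary site will do. Otherwise let $x$ be the center of a seed. For $y\sim x$, let $b_y$ be the sum of $\hat\sigma$ over the other neighbors of $y$, so that $b_y\cdot e_1\ge0$.

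Place a spin $\tau=(u,v)$ at $x$ and optimize its $2d$ neighbors. The terms of $H$ that involve these $2d+1$ sites then sum to

$$
-h_xv-\sum_{y\sim x}|\tau+b_y+h_ye_2|=\text{const}-h_xv-\sum_{y\sim x}\frac{(u+b_y\cdot e_1)^2}{2|h_y|}+O(\epsilon^{-2}).
$$

The contributions of the neighbors that are linear in $v$ cancel, because half of the $h_y$ are positive and half negative. If $0\le u\le\frac12$, moving $\tau$ to $e_1$ gains at least

$$
\frac{3d}{8\epsilon}-\frac1{4\epsilon}-O(\epsilon^{-2})>\gamma .
$$

Hence $|u_x|\ge\frac12$.

Next, let $y\in Q\cap\Lambda$ have a neighbor with $|u|\ge a\ge\delta$. The local field $B$ of $\hat\sigma$ at $y$ satisfies $a\le B\cdot e_1\le|B|\le2\epsilon^2$. Aligning the spin with $B$ gains $\frac12|B|\,\big|\hat\sigma_y-B/|B|\big|^2$, and this is less than $\gamma$. So

$$
|u_y|\ge\frac a{2\epsilon^2}-\sqrt{2\gamma/a}\ge\frac a{4\epsilon^2}.
$$

After at most $d\ell$ steps we get $|u|\ge\delta$ on all of $Q$. A sign change in $Q$ would make folding gain at least $2\delta^2>\gamma$. So $Q$ is good, and the claim is proved. ∎

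### 8.2. Absence of order

By §2.1, $\langle u_0\rangle$ is at most the probability that $0$ is joined to $\Lambda_N^c$ by open bonds. We bound that probability by iterating a conditional moment estimate, in the manner of Dobrushin and Pechersky [DP].

Let $(\varsigma_xe_2)$, with $\varsigma_x=\pm1$, minimize the energy among vertical configurations with boundary condition $e_2$. Stability under single flips gives, for $x\in\Lambda_N$,

$$
K_x:=\varsigma_x\Big(h_x+\sum_{y\sim x}\varsigma_y\Big)\ge\varrho_x:=\operatorname{dist}\big(h_x,\{-2d,\dots,2d\}\big).
$$

Let $L\ge128d^2$ be a constant, to be fixed below. Call $x$ *regular* if $|h_x|\le\epsilon^2$ and $\varrho_x\varrho_y\ge L$ for all $y\sim x$. The variables $\varrho_x$ are independent, with densities at most $C/\epsilon$. Therefore

$$
\mathbb P(x\text{ is not regular})\le C(L)\,\epsilon^{-2}\log\epsilon .\tag{8.1}
$$

All sites considered below lie, with their neighbors, in $\Lambda_N$. Put $\xi_x=\sigma_x-\varsigma_xe_2$ and $f_x=\beta K_x|\xi_x|^2$.

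Given the other spins, $\sigma_x$ has density proportional to $\exp(-f_x/2+\beta\,\xi_x\cdot b)$, where $b=\sum_{y\sim x}\xi_y$. At a regular site,

$$
\beta|\xi_x\cdot b|\le\frac{f_x}8+\frac{2\beta|b|^2}{K_x},\qquad\frac{\beta|b|^2}{K_x}\le\frac{2d}L\sum_{y\sim x}f_y .
$$

The ratio $\int e^{-f_x/8}d\sigma_x\big/\int e^{-5f_x/8}d\sigma_x$ is bounded by an absolute constant. So the conditional mean of $e^{f_x/4}$ is at most $C\exp(\frac{8d}L\sum_{y\sim x}f_y)$. By Jensen's inequality, for $0\le t\le\frac14$,

$$
\mu\big(e^{tf_x}\,\big|\,(\sigma_y)_{y\ne x}\big)\le\exp\Big(Ct+\frac{32d\,t}L\sum_{y\sim x}f_y\Big).\tag{8.2}
$$

For weights $a_x\in[0,\frac14]$, let $\Psi(a)=\log\langle\exp\sum_xa_xf_x\rangle$. Suppose that $a$ is supported on regular sites of one parity. Conditioning on the spins of the other parity and using (8.2), we get

$$
\Psi(a)\le C\|a\|_1+\Psi(a'),\qquad a'_y=\frac{32d}L\sum_{x\sim y}a_x .
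$$

The weights $a'$ are supported on the other parity. Their $\ell^1$ and $\ell^\infty$ norms are at most half those of $a$.

Let $r$ be an even integer and assume that

$$
\beta\le2^r/(8\epsilon^2).\tag{8.3}
$$

Suppose that all sites within distance $r$ of the support of $a$ are regular. Iterate $r$ times, and then use $f_x\le8\beta\epsilon^2$. This gives $\Psi(a)\le C\|a\|_1$. The Cauchy–Schwarz inequality combines the two parities:

$$
\Big\langle\exp\sum_{x\in R}f_x/8\Big\rangle\le C^{|R|}
$$

for every set $R$ whose $r$-neighborhood is regular.

Given $\sigma$, a bond at a regular site is open with probability at most

$$
2\beta|\xi_x||\xi_y|\le8L^{-1/2}e^{(f_x+f_y)/8}.
$$

So $j$ vertex-disjoint bonds inside such a set $R$ are all open with probability at most $(CL^{-1/2})^j$. Here $C$ does not depend on $L$. Fix $L$ so that $(2d)^2CL^{-1/2}\le e^{-2}$.

Tile $\mathbb Z^d$ by disjoint cubes of side $r$. Call a cube *regular* if all sites within distance $2r$ of it are regular. Call it *active* if an open self-avoiding walk of $r$ steps starts in it. There are at most $r^d(2d)^r$ candidate walks, and each contains $r/2$ vertex-disjoint bonds.

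Consider $j$ cubes whose indices agree modulo $6$. Their regularity events are independent, and walks started in different cubes are disjoint. Let $q$ be the probability that a cube is not regular. Summing over the subset of cubes that are not regular, the probability that all $j$ cubes are active, averaged over the field, is at most

$$
(q+r^de^{-r})^j .
$$

Let $r$ be the largest even integer below $c_1(\epsilon^2/\log\epsilon)^{1/d}$. By (8.1), we have $q+r^de^{-r}\le(4d)^{-6^d}$ when $c_1$ is small and $\epsilon$ is large.

Fix $n$ and let $N$ be large. If $0$ is joined to $\Lambda_N^c$, then a self-avoiding path of $n$ adjacent active cubes starts at the cube of the origin. There are at most $(2d)^n$ such paths. Each contains at least $6^{-d}n$ cubes whose indices agree modulo $6$. Hence $\limsup_N\mathbb E\langle u_0\rangle\le2^{-n}$ for every $n$.

Finally, (8.3) holds if $\log\beta\le c\,\epsilon^{2/d}(\log\epsilon)^{-1/d}$. This proves part 2. ∎

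## 9. Estimates on the Randomness

### 9.1. Proof of Lemma 3.1

Let $D$ be a cube of side $n$. If $|h-\bar h|\le\zeta$ on $D$, the terms of $H$ that meet $D$ sum to

$$
\sum_{\langle xy\rangle\subset D}\mathsf e_{xy}+O(n^{d-1}+\zeta n^d),\qquad \mathsf e_{xy}=-u_xu_y-v_xv_y-\frac{\bar h_xv_x+\bar h_yv_y}{2d},
$$

uniformly in all the spins. It therefore suffices to find a periodic $\bar h$ and a trial configuration whose energy per bond is strictly smaller than a lower bound valid for all configurations with $u\equiv0$. We then take $n$ large and $\zeta$ small.

Write $[x]=x_1+\dots+x_d$, and put $t=a/2d$ for the number $a$ chosen below. The hypothesis on $\nu$ leaves two cases.

**Case 1: $\pm a\in\operatorname{supp}\nu$ for some $a\in(0,4d)$.** Take $\bar h_x=(-1)^{[x]}a$, so that $0<t<2$. If $u\equiv0$, then $\mathsf e_{xy}$ is affine in each of $v_x,v_y\in[-1,1]$, and so

$$
\mathsf e_{xy}\ge\min(-1,\,1-2t).
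$$

The trial configuration $v_x=(-1)^{[x]}t/2$, $u_x=\sqrt{1-t^2/4}$ has $\mathsf e_{xy}=-1-t^2/2$. This is smaller than $-1$. It is also smaller than $1-2t$, since the difference is $(t-2)^2/2$.

**Case 2: $0,\pm a\in\operatorname{supp}\nu$ for some $a>0$.** Take $\bar h_x=a\sin(\pi[x]/2)$. An even site $x$ has field $0$. It has $d$ neighbors with field $a$ and $d$ neighbors with field $-a$. If $u\equiv0$, then

$$
\sum_{y\sim x}\mathsf e_{xy}\ge-d\big(|v_x+t|+|v_x-t|\big)\ge-2d\max(1,t).
$$

For the trial configuration, put $e_1$ at even sites, and the unit vector along $e_1+(\bar h_y/2d)e_2$ at odd sites $y$. The same sum then equals $-2d\sqrt{1+t^2}$, which is strictly smaller. ∎

### 9.2. Proof of Proposition 3.2

A given translate of $D$ is a seed with positive probability, because $\bar h$ takes values in the support of $\nu$. Disjoint translates are independent. So the probability $q$ that a block is dirty can be made arbitrarily small, by choosing first $\ell$ and then $M$.

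If more than half the blocks of $\Gamma$ are dirty, then at least $2^{-d-1}|\Gamma|$ pairwise disjoint blocks of $\Gamma$ are dirty. This has probability at most

$$
2^{|\Gamma|}\,q^{\,2^{-d-1}|\Gamma|}.\tag{9.1}
$$

In the quantum case, $|U\cup\partial U|\le(\ell+5)^d|\Gamma|$. By Chebyshev's inequality, (3.1) fails with probability at most

$$
\Big[e^{-aM'}\big(\mathbb Ee^{a|h_0|}\big)^{(\ell+5)^d}\Big]^{|\Gamma|}.
$$

Choose $M'$ large. ∎

### 9.3. Spins in $\mathbb S^{n-1}$

Consider classical spins in $\mathbb S^{n-1}$ with energy $-\sum\sigma_x\cdot\sigma_y-\sum h_x\cdot\sigma_x$, where the law of $h_x$ has full support in $e_1^\perp$. Let $u_x=\sigma_x\cdot e_1$, and let $v_x$ be the vector of the remaining components. The classical arguments of §§2–6 are unchanged, with caps in place of arcs in §6.1. Only the seed needs to be replaced.

Take

$$
\bar h_x=2d\,\sin(\pi[x]/2)\,e_{j(x)},\qquad j(x)=2+\Big(\big\lfloor(x_1-x_2)/2\big\rfloor\bmod(n-1)\Big).
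$$

The fields at the neighbors of an even site $x$ have length $2d$ and sum to zero. By the Cauchy–Schwarz inequality,

$$
\sum_{y\sim x}\mathsf e_{xy}=-\sum_{y\sim x}\sigma_y\cdot\Big(\sigma_x+\frac{\bar h_y}{2d}\Big)\ge-2d\sqrt2 .
$$

Equality holds exactly when $\sigma_x\perp\bar h_y$ and $\sqrt2\,\sigma_y=\sigma_x+\bar h_y/2d$ for every $y\sim x$. It is attained at all even sites simultaneously by taking $\sigma_x=e_1$ there.

Suppose that equality holds at every even site of a cube of side $4n$. Then the even spins in the cube all agree and are orthogonal to $e_2,\dots,e_n$, so they equal $\pm e_1$. By compactness, a configuration with $u\equiv0$ exceeds the lower bound by a fixed positive amount in each such cube. The argument of §9.1 now produces a seed. ∎
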